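\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\SD}{\mathcal{D}}
\newcommand{\SM}{\mathcal{M}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SG}{\mathcal{G}}
\newcommand{\bfD}{\mathbf{D}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\rsect}{\mathrm{R}\Gamma}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\mC}{mC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
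\newtheorem{example}[theorem]{\sc Example}

\title{Irregular Hodge numbers of Fourier transforms of holonomic $\SD$-modules in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kudomi and Takeuchi expressed the generic rank of the Fourier transform of a holonomic D-module on the affine line as the covering degree of its irregular characteristic cycle. For D-modules underlying exponential mixed Hodge modules, we lift this formula from ranks to irregular Hodge numbers and prove it in every dimension, with no assumption on the singularities. Each slope at infinity contributes two values of a Hilbert series on the hyperplane at infinity. The proof attaches to the module a continuous zeta function, on which the Fourier transform acts by a functional equation $s\leftrightarrow 1-s$. We also obtain formulas for the special fibers of the transform and for Fourier transforms on vector bundles.
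\end{abstract}

\section{Introduction}

The stationary phase formula describes the Fourier transform $\SM^\wedge$ of a holonomic $\SD$-module $\SM$ on $X=\CC$ in terms of the singularities of $\SM$. It was developed by Malgrange \cite{Mal91}, Bloch--Esnault \cite{BE04}, Garc\'ia L\'opez \cite{Gar04}, Sabbah \cite{Sab08}, D'Agnolo--Kashiwara \cite{DK18} and others. Kudomi and Takeuchi \cite[Theorem 1.1]{KT23} gave it a geometric form. The exponential factors of $\SM^\wedge$ at infinity and their multiplicities are read off from a Lagrangian cycle $\mathrm{CC}_{\mathrm{irr}}(\SM)$, whose covering degree over the dual line is the generic rank of $\SM^\wedge$. Sorting the branches of this cycle, they find (see \cite[Section 4.4]{KT23})
\begin{equation}\label{eq:KT}
\operatorname{rk}\SM^\wedge=\sum_{a\in X}\operatorname{mult}_{T_a^*X}(\SM)+\sum_{\rho>1}(\rho-1)\,m(\rho),
\end{equation}
where $m(\rho)$ counts the exponential factors of $\SM$ of order $\rho$ at infinity. In higher dimensions, Takeuchi \cite{Tak22} computed the rank as a covering degree for exponential twists of regular modules.

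The $\SD$-modules that come from exponential integrals underlie exponential mixed Hodge modules (see \cite{KS11,Sab18,Moc21}). Their rank is then the sum of finer invariants, the irregular Hodge numbers $h^p$ $(p\in\RR)$, and we ask for the polynomial $\sum h^pq^p$ of $\SM^\wedge$. One cannot simply weight each branch by the spectrum of its stationary point. For $e^{z^3}$ there are two non-degenerate stationary points, which would give $2q^{1/2}$, while the correct answer is $q^{1/3}+q^{2/3}$.

For ordinary mixed Hodge modules on the line, the question was answered by Sabbah--Yu \cite{SY19} and Qin--Zhang \cite{QZ26}. For monodromic ones in any dimension it was answered by T.~Saito \cite{TSa24} (see also Chen--Dirks \cite{CD23}). In these works the module to be transformed is regular, so the second sum in \eqref{eq:KT} is absent; compare \cite[Remark 0.8]{Sab18}. In this paper we treat arbitrary exponential mixed Hodge modules in arbitrary dimension. We assume no regularity, goodness or non-degeneracy.

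To state the results, let $X=\CC^n_z$ and let $Y=\CC^n_w$ be its dual. We denote by $\bfE(X)$ the category of complexes $M$ of mixed Hodge modules on $X\times\CC_t$, modulo those pulled back from $X$. Twisting by $e^t$ and integrating over $t$ gives a holonomic complex on $X$, and the Fourier transform lifts to $M^\wedge\in\bfE(Y)$. An object $Q\in\bfE(\mathrm{pt})$ has an irregular Hodge polynomial $\spec(Q)\in\ZZ[q^\RR]$ (see Section \ref{sec:exp}). We set
\[
h(M):=(-1)^n\spec(M|_z)\qquad(z\in X\text{ generic}).
\]
If $M$ is a single module, this is $\sum h^pq^p$, and its value at $q=1$ is the generic rank. We regard $q$ as a positive real variable different from $1$.

For a rational number $s=k/l$ with $l>0$, we use nearby cycles at $u=0$ to define
\begin{equation}\label{eq:nu}
\nu_sM:=\psi_u\bigl(M(u^{-k}z,u^{-l}t)\bigr),\qquad
\nu_{s\pm}M:=\psi_u\bigl((\nu_sM)(u^{\mp1}z,t)\bigr),
\end{equation}
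where substitution means inverse image. For $s>0$, the complex $\nu_{s-}M$ (resp. $\nu_{s+}M$) retains the exponential factors of order $\le 1/s$ (resp. $<1/s$) at infinity. For $s<0$ the origin takes the place of infinity. We call
\[
m_s(M):=h(\nu_{s-}M)-h(\nu_{s+}M)
\]
the Hodge multiplicity. For $s>0$ its value at $q=1$ is $m(1/s)$, counted along a generic ray (see Remark \ref{rem:q1}).

The complexes $S=\nu_{s\pm}M$ are monodromic both in $z$ and in $t$. Restrict the graded de Rham complex $\gr_F\DR(S)$ to $(X\setminus\{0\})\times\{0\}$, and split its class according to the Hodge index $p$, the weight $\alpha\in\RR$ in $t$ and the weight $\beta\in\RR$ in $z$. This gives classes $\SG^{p,\alpha,\beta}(S)$ of coherent sheaves on $\PP^{n-1}$ (see Section \ref{sec:zeta}). We form their Hilbert series
\begin{equation}\label{eq:L}
L_S(x):=\frac1{1-q^{-1}}\sum_{p,\alpha}\sum_{\beta>0}\chi\bigl(\PP^{n-1},\SG^{p,\alpha,\beta}(S)\bigr)\,q^{p-\alpha}x^\beta .
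\end{equation}
It is a finite combination of the functions $x^\beta/(1-x)^n$, so it can be evaluated at any positive $x\ne1$. We write $L_{s\pm}$ for $L_{\nu_{s\pm}M}$ and set
\begin{align*}
\Delta_s&:=L_{s-}-L_{s+},\qquad
d_s(M):=\Delta_s(q^{-s})-\Delta_s(q^{-1})\quad(s\neq0),\\
d_{\mathrm{fin}}(M)&:=\spec\rsect(X,\nu_0M)+L_{0+}(q^{-1}).
\end{align*}
For $s>0$ the term $d_s(M)$ depends only on the germ of $M$ at infinity. The only global ingredient is $\spec\rsect(X,\nu_0M)$. It is a combination of classical Hodge polynomials, because $\nu_0M$ is monodromic in $t$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $M\in\bfE(X)$. Then $\Delta_s=0$ for all but finitely many $s\in\QQ$, and
\begin{equation}\label{eq:mult}
m_{1-s}(M^\wedge)=d_s(M)\qquad(s\in\QQ\setminus\{0\}).
\end{equation}
Moreover the irregular Hodge numbers of $M^\wedge$ are given by
\begin{equation}\label{eq:main}
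h(M^\wedge)=d_{\mathrm{fin}}(M)+\sum_{0<s<1}d_s(M).
\end{equation}
\end{theorem}

For $n=1$ and $q\to1$, the term $d_s(M)$ tends to $(\rho-1)m(\rho)$ with $\rho=1/s$, so \eqref{eq:main} refines \eqref{eq:KT}. In the same way, \eqref{eq:mult} refines the multiplicities in \cite[Theorem 1.1]{KT23}. We stress that it counts the exponential factors of a given order together, and that it says nothing about Stokes matrices.

Next we consider an arbitrary point $b\in Y$. Set $M^b:=Me^{-\langle z,b\rangle}$. Let $h_b^{\mathrm{reg}}(M^\wedge)$ be the polynomial $h$ of the Verdier specialization of $M^\wedge$ at $b$. It refines the regular rank, which for $n=1$ is computed in \cite[Theorem 1.2]{KT23}.

\begin{theorem}\label{thm:point}
The series $L_{s\pm}$ of $M^b$ is independent of $s\gg0$ and of the sign. Denote it by $L^b_\infty$. Then
\begin{align*}
h_b^{\mathrm{reg}}(M^\wedge)&=h(M^\wedge)+\sum_{s>1}d_s(M^b),\\
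(-1)^n\spec(M^\wedge|_b)&=h_b^{\mathrm{reg}}(M^\wedge)+\lim_{x\to\infty}L^b_\infty(x)-L^b_\infty(q^{-1}).
\end{align*}
\end{theorem}

Both theorems are aspects of a single function. Set $g(s):=(q^s-q)/(1-q^s)$.

\begin{theorem}\label{thm:zeta}
For $s\in\QQ\setminus\{0\}$ the expression
\[
Z(M,s):=\spec\bigl((\nu_{s\pm}M)|_0\bigr)+L_{s\pm}(q^{-s})
\]
does not depend on the sign. It extends to a continuous function of $s\in\RR\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $Z(M^\wedge,s)=g(s)^n\,Z(M,1-s)$ for $s\ne0,1$.
\item[\rm(ii)] $\lim_{s\to0}g(s)^{-n}Z(M,s)=h(M)$ and $Z(M,1)=h(M^\wedge)$.
\item[\rm(iii)] If $q<1$, then $Z(M,s)$ tends to $\spec(M|_0)$ as $s\to-\infty$, and to $\spec\rsect_c(X,M)$ as $s\to+\infty$.
\item[\rm(iv)] $Z(M,1/d)=\spec\rsect_c(X,Me^f)$ for a generic homogeneous polynomial $f$ of degree $d\ge1$.
\end{enumerate}
\end{theorem}

For the constant module we have $Z(M,s)=g(s)^n$, and (iv) is Steenbrink's formula \cite{Ste77} for the spectrum of a homogeneous isolated singularity.

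Several known ideas enter the proofs. The functors $\nu_s$ are Hodge-module versions of the Gr\"obner deformations of \cite{SST00}. Lemma \ref{lem:commute} is a variant, in the Grothendieck group, of results of Sabbah \cite{Sab87} and Kochersperger \cite{Koc21}. We view the Fourier transform as a Radon transform, following Brylinski \cite{Bry86}. We also use the motivic Chern classes of \cite{BSY10} in their equivariant form (see \cite{Web16}), together with Sch\"urmann's specialization formula \cite{Sch09}. The name ``zeta function'' is suggested by the resemblance of (i) to Tate's local functional equation.

In Section \ref{sec:bundle} we extend \eqref{eq:main} to vector bundles. In Section \ref{sec:example} we evaluate it for a family of irregular connections of higher rank on $\CC^n$.

\section{Preliminaries}

\subsection{Mixed Hodge modules}

Varieties are quasi-projective over $\CC$. We write $\bfD(V)$ for the bounded derived category of algebraic mixed Hodge modules on $V$ with complex coefficients. We refer to \cite{Sai88,Sai90} for the theory, and to \cite[Section 3.2]{DS13} and \cite{SS} for complex coefficients. All functors, including $\psi_u$, are normalized to agree with those for the underlying constructible complexes. A morphism is an isomorphism as soon as it is one on these complexes.

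We write $[K]$ for the class of $K$ in the Grothendieck group and $\LL$ for the Tate twist $(-1)$. This group is free on the simple objects and $\LL$ raises weights, so $1-\LL$ is injective.

For $0\le\alpha<1$ let $\SK_\alpha$ be the rank one variation of type $(0,0)$ on $\CC^*$ with monodromy $e^{2\pi i\alpha}$. The functor $\psi_u$ commutes with proper direct images and smooth inverse images. Once its monodromy is forgotten, it is unchanged by a base change $u\mapsto u^c$ $(c\geq1)$ and by twisting with $\SK_\alpha(u)$. Let $\psi_u^{\mathrm{un}}$ be its unipotent part, and let $i$, $j$ be the inclusions of $\{u=0\}$, $\{u\ne0\}$. Then
\begin{equation}\label{eq:link}
\psi_uK\simeq\bigoplus_\alpha\psi_u^{\mathrm{un}}\bigl(K\otimes\SK_\alpha(u)\bigr),\qquad
[i^*j_*K]=(1-\LL)[\psi_u^{\mathrm{un}}K].
\end{equation}

For an action $\lambda$ of $\CC^*$ on $V$ we set
\[
\ini_\lambda K:=\psi_u(a_\lambda^*K),\qquad a_\lambda(u,v):=\lambda(u)^{-1}v .
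\]
On a vector bundle we write $\ini_1$ for the action by homotheties and $\ini_{-1}$ for the inverse action. Thus $\ini_{-1}$ is the specialization of Verdier \cite{Ver83}.

\begin{lemma}\label{lem:zero}
Let $\varpi\colon W\to V$ be a vector bundle with zero section $i$, and let $K\in\bfD(W)$. Then $i^*\ini_{-1}K\simeq i^*K$ and $i^*\ini_1K\simeq\varpi_*K$. If $K$ is conic, then $i^*\ini_\lambda K\simeq\ini_\lambda i^*K$ for every action $\lambda$ by bundle automorphisms.
\end{lemma}

\begin{proof}
There are natural morphisms $i^*\psi_u\to\psi_ui^*$ and $\psi_u\varpi_*\to\varpi_*\psi_u\to i^*\psi_u$, so it suffices to compare stalks. The stalk of $\ini_{\mp1}K$ at a point of the zero section is the cohomology of $K$ on the product of a small ball in $V$ and a ball of radius $\varepsilon|u|^{\pm1}$ in the fiber, where $0<|u|\ll\varepsilon$. This gives the first two isomorphisms. For a conic complex a ball in the fiber may be replaced by its center, which gives the last one.
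\end{proof}

\subsection{Monodromic complexes and their characteristic classes}

Let a torus $G$ act on a smooth variety $V$ by $a\colon G\times V\to V$. A complex is \emph{$G$-monodromic} if its cohomology sheaves are locally constant on the orbits. Equivalently, its micro-support is orthogonal to the orbits. A mixed Hodge module $S$ is \emph{homogeneous} if $a^*S\simeq\SK\boxtimes S$ for a unitary rank one variation $\SK$ on $G$.

A simple monodromic module $S$ is homogeneous. Indeed, $a^*S$ is simple up to shift, and its underlying complex is semisimple and locally constant along $G$. Choose a rank one system $\SK$ occurring along $G$. It is unitary, since the local monodromy of a Hodge module has eigenvalues of modulus one. By adjunction, $\SK^{-1}\otimes a^*S$ has a non-zero subobject pulled back from $V$. By simplicity this subobject is everything.

Hence the class of a monodromic complex is a combination of classes of homogeneous modules. The complex $\ini_\lambda K$ is $\lambda$-monodromic, because $a_\lambda^*K$ is equivariant for an action that rescales $u$. If $G$ commutes with $\lambda$, then $\ini_\lambda$ preserves $G$-monodromic complexes and homogeneous modules.

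Let $S$ be homogeneous. The steps of its Hodge filtration $F^\bullet$ are then $G$-equivariant coherent sheaves. We normalize their weights to be the eigenvalues of the vector fields of $G$ acting through $\SD_V$. These weights lie in a real translate of the character lattice. Let $K^G(V)$ be the Grothendieck group of equivariant coherent sheaves, with scalars extended to real characters. We set
\[
\mC(S):=\sum_p[\gr_F^p\DR(S)]\,q^p\ \in K^G(V)[q^{\pm1}].
\]
Morphisms of Hodge modules are strict and preserve these weights. So $\mC$ extends additively to monodromic complexes. For example, $\mC(\CC_V)=\sum_p(-q)^p[\Omega_V^p]$.

The class $\mC$ is compatible with external products and with restriction to subtori. For an equivariant morphism $f$ we have
\begin{align}
\mC(f_*S)&=f_*\mC(S)&&(f\text{ projective}),\label{eq:push}\\
\mC(f^*S)&=f^*\mC(S)\cdot\textstyle\sum_p(-q)^p[\Omega_f^p]&&(f\text{ smooth}).\label{eq:pull}
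\end{align}
As in \cite{BSY10}, the first formula follows from Saito's strictness theorem \cite{Sai88,Sai90}, and the second from the filtration of forms by their degree along the base. Both arguments use only natural morphisms of filtered complexes, so they respect the action of $G$. Restrictions and fibers of classes in $K^G$ are always taken in the derived sense.

\begin{example}\label{ex:kummer}
Let $j\colon\CC^*\hookrightarrow\CC_v$. The $\SD$-module of $j_!\SK_\alpha[1]$ is $\SD/\SD(v\partial_v+\alpha)$ with the order filtration. Its graded module is $\CC[v,\xi]/(v\xi)$, with a generator of weight $-\alpha$. The graded de Rham differential is multiplication by $\xi\,dv$. So $\gr_F\DR$ is acyclic in weights $\le0$. In each weight $>0$ it maps isomorphically to the corresponding part of its sections over $\CC^*$. If $v$ has weight $y$, the Hilbert series of $\mC(j_!\SK_\alpha)$ is therefore $(1-q)y^{1-\alpha}/(1-y)$.
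\end{example}

\subsection{Exponential Hodge modules}\label{sec:exp}

Let $\pi\colon V\times\CC_t\to V$ be the projection, and set $\bfE(V):=\bfD(V\times\CC)/\pi^*\bfD(V)$. See \cite{KS11,Moc21,Vir26} for this formalism and its $\SD$-module realization. Direct and inverse images, and in particular $M|_z$ and $\rsect(V,M)$, are taken with the factor $\CC_t$ kept fixed. An ordinary Hodge complex on $V$ is placed on $t=0$. For a regular function $f$ we set $Me^f:=M(z,t-f(z))$.

The Fourier transform of $M\in\bfE(X)$ is
\[
M^\wedge:=\mathrm{pr}_{Y!}\bigl((\mathrm{pr}_X^*M)\,e^{-\langle z,w\rangle}\bigr)[n]\ \in\bfE(Y).
\]
Thus $M^\wedge|_b=\rsect_c(X,M^b)[n]$, and $(M^b)^\wedge$ is the translate $M^\wedge(w+b,t)$.

For $K\in\bfD(\mathrm{pt})$ let $e(K):=\sum_{i,p}(-1)^i\dim\gr_F^pH^i(K)\,q^p$. For $Q\in\bfD(\CC_t)$ let $\psi_{\infty,\alpha}Q$ be the part of $\psi_{1/t}Q$ on which the monodromy along a large counterclockwise circle has eigenvalue $e^{2\pi i\alpha}$. We set
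\begin{equation}\label{eq:sp}
\spec(Q):=e\bigl(\rsect(\CC_t,Q)\bigr)-\sum_{0\le\alpha<1}q^\alpha e(\psi_{\infty,\alpha}Q).
\end{equation}
This is additive and vanishes on constant complexes.

Up to constants, every module $Q$ has vanishing cohomology. For such $Q$, by \cite[(7)]{SY19} and \cite[Proposition 3.0.1]{QZ26}, the irregular Hodge number of index $p+\alpha$ is the limit Hodge number of index $p$ of $\psi_{\infty,\alpha}Q$. So \eqref{eq:sp} is the irregular Hodge polynomial. Our proofs use only \eqref{eq:sp}.

By Lemma \ref{lem:zero}, the conic complex $\ini_1Q$ has the same cohomology as $Q$. It also has the same nearby cycles at infinity. Hence
\begin{equation}\label{eq:spin}
\spec(\ini_1Q)=\spec(Q).
\end{equation}

\section{Specializations of exponential Hodge modules}

Let $T=(\CC^*)^2$ act on $E:=X\times\CC_t$ by rescaling the two factors, and identify its cocharacters with $\ZZ^2$. Then \eqref{eq:nu} reads $\nu_{k/l}=\ini_{(k,l)}$ and $\nu_{s\pm}=\ini_{(\pm1,0)}\nu_s$. We also set
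\[
\nu_{\pm\infty}M:=\nu_0\ini_{(\pm1,0)}M .
\]
Throughout this section we fix a representative $M\in\bfD(E)$.

\subsection{Finiteness of the jumps}

\begin{lemma}\label{lem:commute}
Let $K\in\bfD(V\times T)$. There is a finite set $\Sigma$ of rational rays in $\RR^2$ with the following property. Let $\lambda_1,\lambda_2$ be a basis of $\ZZ^2$ whose open cone meets no ray of $\Sigma$, and write the points of $T$ as $\lambda_1(u_1)\lambda_2(u_2)$. Then
\[
[\psi_{u_2}\psi_{u_1}K]=[\psi_{u_1}\psi_{u_2}K].
\]
\end{lemma}

\begin{proof}
Let $j\colon V\times T\hookrightarrow V\times\CC^2_{u_1,u_2}$. We shall choose $\Sigma$ so that, for every unitary rank one $\SK$ on $T$, the following holds, also with the indices exchanged:
\begin{itemize}
\item[$(*)$] the restriction of $j_*(K\otimes\SK)$ to $\{u_1=0\}$ is the direct image of its restriction to $\{u_1=0,\ u_2\ne0\}$.
\end{itemize}
Granting $(*)$, two applications of \eqref{eq:link} give
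\[
\bigl[j_*(K\otimes\SK)|_{u_1=u_2=0}\bigr]=(1-\LL)^2\bigl[\psi^{\mathrm{un}}_{u_2}\psi^{\mathrm{un}}_{u_1}(K\otimes\SK)\bigr].
\]
The left side is symmetric in $u_1,u_2$. Cancelling $(1-\LL)^2$ and summing over $\SK$ proves the lemma.

Condition $(*)$ concerns only the underlying constructible complexes. After stratifying, independently of $\SK$, we may replace $K\otimes\SK$ by the direct image of a local system $\mathcal L$ on a smooth connected locally closed subvariety $U\subset V\times T$.

Choose a smooth $\overline U\supset U$ that is proper over $V\times(\PP^1)^2$ and has simple normal crossing boundary. The orders of the two coordinates of $T$ along the boundary components define a map $\phi$ from the cone complex of $(\overline U,U)$ to $\RR^2$. It is linear on each cone. We put into $\Sigma$ the non-zero images of the rays.

Now let $\lambda_1,\lambda_2$ be as in the statement. Subdivide the cone complex along $\phi^{-1}(\RR\lambda_1)$ and $\phi^{-1}(\RR\lambda_2)$, and then triangulate it without adding rays. On the resulting toroidal modification of $\overline U$ (see \cite{KKMS}), the functions $u_1,u_2$ are morphisms to $\PP^1$. The open set $U'$ where both are finite is proper over $V\times\CC^2$.

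A ray of the subdivision mapping into the open cone of $\lambda_1,\lambda_2$ would be a ray of the original complex. By the choice of $\Sigma$ there is no such ray. So the divisors of $u_1$ and $u_2$ on $U'$ have no common component.

By proper base change it suffices to prove $(*)$ for $\mathcal L$ on $U'$. Locally, $(U',U)$ is the quotient of a normal crossing pair by a finite group. We may pass to this cover, because $\mathcal L$ is a direct summand of the direct image of its pull-back. On the cover, $u_1$ and $u_2$ are, up to units, monomials in disjoint sets of coordinates. Moreover $\mathcal L$ is an iterated extension of external products of rank one systems. Now $(*)$ follows from the K\"unneth formula.
\end{proof}

\begin{proposition}\label{prop:chamber}
Finitely many rational numbers cut $\RR$ into open intervals $I$ with the following property. All the classes $[\nu_{s+}M]$, for $s$ in $I$ or its left end point, and $[\nu_{s-}M]$, for $s$ in $I$ or its right end point, coincide. For the two unbounded intervals the common class is $[\nu_{-\infty}M]$ and $[\nu_{+\infty}M]$ respectively.
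\end{proposition}

\begin{proof}
Let $S$ be homogeneous for a cocharacter $\lambda$. Then $a_{\lambda'+\lambda}^*S$ and $a_{\lambda'}^*S$ differ by a factor $\SK_\alpha(u)$, so they have the same nearby cycles. Also, $\ini_{\lambda'}$ is unchanged if $\lambda'$ is replaced by a positive multiple. We conclude that for any $\lambda$-monodromic $S$,
\begin{equation}\label{eq:side}
\begin{gathered}
{[\ini_\lambda S]}=[S],\ \text{and $[\ini_{\lambda'}S]$ depends only on}\\
\text{the side of the line $\RR\lambda$ on which $\lambda'$ lies.}
\end{gathered}
\end{equation}

Apply Lemma \ref{lem:commute} to the pull-back of $M$ by $E\times T\to E$, $(e,\tau)\mapsto\tau^{-1}e$. By smooth base change it gives
\[
[\ini_{\lambda_2}\ini_{\lambda_1}M]=[\ini_{\lambda_1}\ini_{\lambda_2}M]=:C(\lambda_1,\lambda_2)
\]
for every basis whose open cone avoids $\Sigma$.

Cut the half plane $\{l\ge0\}$ into finitely many such cones. For each of them, \eqref{eq:side} yields
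\[
C(\lambda_1,\lambda_1+\lambda_2)=C(\lambda_1,\lambda_2)=C(\lambda_1+\lambda_2,\lambda_2).
\]
Every rational ray inside the cone appears after finitely many subdivisions of this kind. By \eqref{eq:side} again, $[\nu_{s\pm}M]$ and $[\nu_{\pm\infty}M]$ are the classes $C$ of the cones adjacent to the corresponding rays. The assertion follows.
\end{proof}

\begin{remark}\label{rem:q1}
For $s>0$, \eqref{eq:side} shows that $[\nu_{s\pm}M]=[\ini_{(0,\mp1)}\nu_sM]$. These are the specializations of $\nu_sM$ at $t=0$ and at $t=\infty$. They are local on $X$, so on $X\setminus\{0\}$ they depend only on the germ of $M$ at infinity.

The following interpretation is not needed in the proofs. At $q=1$, $\spec(Q)$ counts the vanishing cycles of $Q$. Let $t=f_i(z)$ be the singular points of a module $M$ over a generic ray. Those of order $\le1/s$ at infinity remain finite in $\nu_sM$, and those of order $<1/s$ tend to $t=0$. So at $q=1$, $m_s(M)$ counts the $f_i$ of order exactly $1/s$, with multiplicities. By Roucairol \cite{Rou07}, the polar parts of the $f_i$ are the exponential factors along the ray.
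\end{remark}

\subsection{Zeta functions of monodromic complexes}\label{sec:zeta}

Let $x$ and $y$ be the weights of the functions $z_i$ and $t$. For a $T$-monodromic $S\in\bfD(E)$, let $\ch_0(S)\in\ZZ[q^{\pm1},x^\RR,y^\RR]$ be the character of the fiber of $\mC(S)$ at the origin. We set
\[
\kappa_S(x):=\frac{\ch_0(S)|_{y=q^{-1}}}{1-q^{-1}},\qquad Z_S(x):=\frac{\kappa_S(x)}{(1-x)^n}.
\]
By the Koszul resolution, $(1-q^{-1})Z_S$ is the Hilbert series of $\mC(S)|_{t=0}$, evaluated at $y=q^{-1}$.

The direct image of $\mC(S)|_{(X\setminus\{0\})\times\{0\}}$ on $\PP^{n-1}$ decomposes by weights. We define $\SG^{p,\alpha,\beta}(S)$ as the coefficient of $q^py^\alpha x^\beta$. Only finitely many triples $(p,\alpha,\beta\bmod\ZZ)$ occur, and $\SG^{p,\alpha,\beta+1}=\SG^{p,\alpha,\beta}(1)$. This makes \eqref{eq:L} precise.

If $S\in\pi^*\bfD(X)$, then $\mC(S)$ is divisible by $1-qy$ by \eqref{eq:pull}, so $Z_S=L_S=0$. The functors $\ini_\lambda$ preserve $\pi^*\bfD(X)$. Hence all our invariants depend only on the image of $M$ in $\bfE(X)$.

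\begin{lemma}\label{lem:expand}
We have $Z_S(x)=\spec(S|_0)+L_S(x)$.
\end{lemma}

\begin{proof}
Both sides are additive, so it suffices to treat two cases.

First assume that $S$ is supported on $\{z=0\}$. Its class is a combination, with constant Hodge structures as coefficients, of the point $t=0$ and the complexes $j_!\SK_\alpha(t)$. For the point both sides equal $1$. For $j_!\SK_\alpha$, Example \ref{ex:kummer} gives
\[
Z_S=\frac{(1-q)q^{\alpha-1}}{1-q^{-1}}=-q^\alpha,
\]
in agreement with \eqref{eq:sp}.

Next assume that $S$ is the extension by zero of a homogeneous module $S^\circ$ on $(X\setminus\{0\})\times\CC$. Let $\widetilde X\to X$ be the blow-up of the origin. It is a line bundle over $\PP^{n-1}$. Let $\widetilde S$ be the extension of $S^\circ$ by zero to $\widetilde X\times\CC$. By \eqref{eq:push}, the Hilbert series of $\mC(S)|_{t=0}$ can be computed from $\widetilde S$.

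Locally on $\PP^{n-1}$, homogeneity shows that $\widetilde S$ is the external product of some $j_!\SK_\alpha[1]$ on the fiber with a module on $\PP^{n-1}\times\CC$. By Example \ref{ex:kummer}, $\gr_F\DR(\widetilde S)$ is therefore acyclic in the weights $\beta\le0$. In the weights $\beta>0$ it agrees with $\gr_F\DR(S^\circ)$. Restricting to $t=0$ and taking Euler characteristics, we get $Z_S=L_S$.
\end{proof}

We write $Z_{s\pm}$ and $Z_{\pm\infty}$ for the functions $Z_S$ of $S=\nu_{s\pm}M$ and $S=\nu_{\pm\infty}M$. Lemmas \ref{lem:zero} and \ref{lem:expand} together with \eqref{eq:spin} give three of their constant terms:
\begin{equation}\label{eq:const}
\begin{gathered}
Z_{-\infty}(0)=\spec(M|_0),\qquad Z_{+\infty}(0)=\spec\rsect(X,M),\\
Z_{0+}(0)=\spec\rsect(X,\nu_0M).
\end{gathered}
\end{equation}

\subsection{Crossing a jump}

The other constant terms are determined by the following continuity property.

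\begin{proposition}\label{prop:cont}
For every $s\in\QQ$ we have $\kappa_{\nu_{s-}M}(q^{-s})=\kappa_{\nu_{s+}M}(q^{-s})$. For $s=0$ the common value is $(q-1)^nh(M)$.
\end{proposition}

\begin{proof}
Write $s=k/l$ in lowest terms, and let $G\subset T$ be the image of the cocharacter $(k,l)$. For a $G$-monodromic $S$, let $\ch_0^G(S)\in\ZZ[q^{\pm1},v^\RR]$ be the character of the fiber of $\mC(S)\in K^G(E)[q^{\pm1}]$ at the origin. We claim that
\begin{equation}\label{eq:flat}
\ch_0^G(\ini_\lambda S)=\ch_0^G(S)\qquad(\lambda\in\ZZ^2).
\end{equation}

We may assume that $S$ is a homogeneous module. Consider $S':=j_*a_\lambda^*S$ on $\CC_u\times E$, with $G$ acting trivially on $u$. By \eqref{eq:pull},
\[
\mC(S')|_{u=1}=(1-q)\mC(S).
\]
To restrict to $u=0$ we argue as in \cite{Sch09}. Let $V^\bullet$ be the Kashiwara--Malgrange filtration of the $\SD$-module of $S'[1]$ along $u=0$. We use two consequences of its compatibility with $F$ (see \cite[Section 3.2]{Sai88} and \cite{Sai90}). First, the de Rham complex is filtered quasi-isomorphic to $\Omega^\bullet(\log u)\otimes V^0$. Second, $u$ acts injectively on $\gr_FV^0$ with cokernel $\gr_F(V^0/V^1)$.

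This cokernel is an iterated extension of the $\gr_F\gr_V^a$ $(0\le a<1)$, whose sum is $\gr_F$ of the nearby cycles. All these objects are $G$-equivariant. Hence
\[
\mC(S')|_{u=0}=(1-q)\mC(\ini_\lambda S),
\]
where the factor $1-q$ comes from $du/u$.

On the line $\CC_u\times\{0\}$, each weight component of $\mC(S')$ has the same rank at $u=0$ and at $u=1$. This proves \eqref{eq:flat}.

Now take $S=\nu_sM$ and $\lambda=(\pm1,0)$. We find that $\ch_0(\nu_{s-}M)$ and $\ch_0(\nu_{s+}M)$ both become $\ch_0^G(\nu_sM)$ under the substitution $x=v^k$, $y=v^l$. Setting $v=q^{-1/l}$ gives the first assertion.

Let $s=0$ and $S=\nu_0M$. Then $G$ fixes $X\times\{0\}$, so $\ch_0^G(S)$ can be computed at a generic point $(z,0)$ instead of the origin. Cutting along $t=0$, we write $[S]$ as a combination of classes $[K\boxtimes Q]$, with $K\in\bfD(X)$ and $Q$ monodromic on $\CC_t$. The class $\mC(K)$ has rank $(1-q)^ne(K|_z)$. So the first case of Lemma \ref{lem:expand} shows that the common value is $(1-q)^n\spec(S|_z)$.

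By generic base change, $S|_z\simeq\ini_1(M|_z)$. We conclude by \eqref{eq:spin}. This also shows that $h(M)$ is well defined.
\end{proof}

Applying the proposition to a $T$-monodromic complex $S$ and using \eqref{eq:side}, we obtain
\begin{equation}\label{eq:rank}
\kappa_S(1)=(q-1)^nh(S).
\end{equation}
In particular $h(M)=h(\nu_{0\pm}M)$ for every $M$.

By Lemma \ref{lem:expand}, $Z_{s+}-Z_{s-}+\Delta_s$ is independent of $x$. For $s\ne0$ we can evaluate it at $x=q^{-s}$ by Proposition \ref{prop:cont}. This gives
\begin{equation}\label{eq:jump}
Z_{s+}(x)-Z_{s-}(x)=\Delta_s(q^{-s})-\Delta_s(x)\qquad(s\ne0).
\end{equation}

\section{Fourier transforms and their irregular Hodge numbers}

\subsection{Fourier transforms of the specializations}

Set $\widehat E:=Y\times\CC_{\hat t}$, and let $j\colon E\hookrightarrow\overline E=\PP^{n+1}$ be the projective compactification. Consider the incidence variety
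\[
H:=\bigl\{([z_0:z:t],(w,\hat t))\mid t=\langle z,w\rangle+z_0\hat t\,\bigr\}\subset\overline E\times\widehat E .
\]
The projection $p_1\colon H\to\overline E$ is smooth, and $p_2\colon H\to\widehat E$ is a $\PP^n$-bundle. By the definition of the Fourier transform,
\[
M^\wedge=p_{2*}p_1^*j_!M[n].
\]
All these maps are $T$-equivariant if $\hat t$ has weight $y$ and the $w_i$ have weight $\hat x:=y/x$. So the cocharacter $(k,l)$ on $E$ corresponds to $(l-k,l)$ on $\widehat E$.

\begin{proposition}\label{prop:commute}
In $\bfE(Y)$ we have $(\ini_{(k,l)}M)^\wedge\simeq\ini_{(l-k,l)}(M^\wedge)$. In particular
\[
(\nu_sM)^\wedge\simeq\nu_{1-s}(M^\wedge),\qquad(\nu_{s\pm}M)^\wedge\simeq\nu_{(1-s)\mp}(M^\wedge).
\]
\end{proposition}

\begin{proof}
The functor $p_{2*}p_1^*$ commutes with $\ini_\lambda$ by smooth and proper base change. The cone of $j_!\ini_\lambda M\to\ini_\lambda j_!M$ is supported on $\{z_0=0\}$. There the equation of $H$ does not involve $\hat t$. Hence $p_{2*}p_1^*$ sends this cone into $\pi^*\bfD(Y)$.
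\end{proof}

The next result is a stationary phase formula in $K$-theory. For ordinary monodromic Hodge modules it is a numerical counterpart of the results of \cite{TSa24,CD23}.

\begin{proposition}\label{prop:fe}
For a $T$-monodromic complex $S$ we have
\begin{equation}\label{eq:fe}
Z_{S^\wedge}(\hat x)=\Bigl(\frac{1-q\hat x}{\hat x-1}\Bigr)^nZ_S\Bigl(\frac1{q\hat x}\Bigr),\qquad h(S^\wedge)=Z_S(q^{-1}).
\end{equation}
\end{proposition}

\begin{proof}
Let $H_0:=p_2^{-1}(0)$. We identify it with the hyperplane $\{t=0\}\subset\overline E$. By \eqref{eq:push}, \eqref{eq:pull} and base change,
\[
\ch_0(S^\wedge)=(-1)^n\chi^T\Bigl(H_0,\ \mC(j_!S)|_{H_0}\cdot\sum_p(-q)^p\bigl[\Omega^p_{p_1}|_{H_0}\bigr]\Bigr),
\]
where $\chi^T$ is the equivariant Euler characteristic.

The fiber of $p_1$ over $[z_0:z:0]$ is the hyperplane $\langle z,w\rangle+z_0\hat t=0$. So the section $d\hat t$ of the rank $n$ bundle $\Omega^1_{p_1}|_{H_0}$ vanishes only at the point $z=0$. Near this point it equals $-\sum z_i\,dw_i$, so the zero is simple.

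The section has weight $y$. Its Koszul complex therefore gives
\[
\sum_p(-y^{-1})^p\bigl[\Omega^p_{p_1}|_{H_0}\bigr]=(-y^{-1}\hat x)^n[\mathcal O_{\{z=0\}}]\quad\text{in }K^T(H_0).
\]
Setting $y=q^{-1}$, so that $x=1/(q\hat x)$, we obtain
\begin{equation}\label{eq:kappa}
\kappa_{S^\wedge}(\hat x)=(q\hat x)^n\kappa_S\bigl(1/(q\hat x)\bigr).
\end{equation}
Dividing by $(1-\hat x)^n$ gives the first formula. Setting $\hat x=1$ in \eqref{eq:kappa} and using \eqref{eq:rank} gives the second.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:main} and \ref{thm:point}}

We begin with Theorem \ref{thm:main}. The finiteness assertion follows from Proposition \ref{prop:chamber}. By Propositions \ref{prop:commute} and \ref{prop:fe},
\begin{equation}\label{eq:key}
h\bigl(\nu_{(1-s)\mp}(M^\wedge)\bigr)=Z_{s\pm}(q^{-1})\qquad(s\in\QQ).
\end{equation}
Subtracting the two equalities and using \eqref{eq:jump}, we get
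\[
m_{1-s}(M^\wedge)=Z_{s+}(q^{-1})-Z_{s-}(q^{-1})=d_s(M)\qquad(s\ne0).
\]
This is \eqref{eq:mult}.

Now take $s=1$ in \eqref{eq:key}. Adding up the jumps between $0$ and $1$ by Proposition \ref{prop:chamber}, we find
\[
h(M^\wedge)=h\bigl(\nu_{0+}(M^\wedge)\bigr)=Z_{1-}(q^{-1})=Z_{0+}(q^{-1})+\sum_{0<s<1}d_s(M).
\]
Finally $Z_{0+}(q^{-1})=d_{\mathrm{fin}}(M)$ by Lemma \ref{lem:expand} and \eqref{eq:const}. This proves Theorem \ref{thm:main}. \qed

\medskip
For Theorem \ref{thm:point} we may replace $M$ by $M^b$ and assume $b=0$. The first assertion follows from Proposition \ref{prop:chamber}. Since $\nu_0$ does not change $h$, we have $h_0^{\mathrm{reg}}(M^\wedge)=h(\nu_{-\infty}(M^\wedge))$. By \eqref{eq:key} for $s\gg0$ and \eqref{eq:jump},
\[
h_0^{\mathrm{reg}}(M^\wedge)=Z_{+\infty}(q^{-1})=Z_{1+}(q^{-1})+\sum_{s>1}d_s(M).
\]
Here $Z_{1+}(q^{-1})=h(M^\wedge)$ by \eqref{eq:key}, which proves the first formula.

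Next let $\hat x\to0$ in \eqref{eq:fe} for $S=\nu_{s+}M$ with $s\gg0$. Using \eqref{eq:const} for $M^\wedge$, we obtain
\begin{equation}\label{eq:infty}
\lim_{x\to\infty}Z_{+\infty}(x)=(-1)^n\spec(M^\wedge|_0)=\spec\rsect_c(X,M).
\end{equation}
The difference $Z_{+\infty}-L^0_\infty$ is independent of $x$, so the second formula follows. \qed

\begin{remark}
Let $n=1$. Then
\[
\Delta_s(x)=\frac{q-1}{1-x}\sum_{0<\beta\le1}\eta_\beta\,x^\beta ,
\]
where $\eta_\beta\in\ZZ[q^\RR]$ is the part of $m_s(M)$ with monodromy eigenvalue $e^{-2\pi i\beta}$ in $z$. As $q\to1$, $\Delta_s(q^{-s})$ tends to $\rho\,m(\rho)$ and $\Delta_s(q^{-1})$ tends to $m(\rho)$, where $\rho=1/s>0$. Thus the sum in \eqref{eq:main} tends to the second sum in \eqref{eq:KT}. Likewise, the sum in Theorem \ref{thm:point} tends to $-d(\SM)^b$ in the notation of \cite[Theorem 1.2]{KT23}.
\end{remark}

\subsection{The proof of Theorem \ref{thm:zeta} and a related result}

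By Lemma \ref{lem:expand} we have $Z(M,s)=Z_{s\pm}(q^{-s})$. Proposition \ref{prop:cont} shows that this does not depend on the sign. Together with Proposition \ref{prop:chamber}, it also gives the continuous extension.

For rational $s$, (i) follows from Proposition \ref{prop:commute} and \eqref{eq:fe} with $\hat x=q^{-s}$. It extends to real $s$ by continuity.

For (ii), note that $g(s)^{-n}Z_S(q^{-s})=\kappa_S(q^{-s})/(q^{1-s}-1)^n$. So the limit is given by Proposition \ref{prop:cont}. The value at $s=1$ is given by \eqref{eq:key}.

Assertion (iii) follows from \eqref{eq:const} and \eqref{eq:infty}.

For (iv), let $\iota\colon X\to\mathrm{Sym}^dX$ be the Veronese map. It is finite and homogeneous of degree $d$, so $\nu_{(ds)\pm}(\iota_*M)\simeq\iota_*\nu_{s\pm}M$. By \eqref{eq:push}, $\iota_*$ preserves Hilbert series, that is, $Z_{\iota_*S}(x^d)=Z_S(x)$. Hence
\[
Z(M,1/d)=Z(\iota_*M,1)=h\bigl((\iota_*M)^\wedge\bigr).
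\]
The linear forms on $\mathrm{Sym}^dX$ are the forms $f$ of degree $d$ on $X$. So the last polynomial is $\spec\rsect_c(X,Me^f)$ for generic $f$. \qed

\medskip
Setting $x=0$ in \eqref{eq:jump} and using \eqref{eq:const}, we also obtain an index formula for irregular Hodge numbers. Through a closed embedding it applies to any affine variety.

\begin{corollary}
For any $M\in\bfE(X)$ we have
\[
\spec\rsect(X,M)=\spec\rsect(X,\nu_0M)+\sum_{s>0}\Delta_s(q^{-s}).
\]
\end{corollary}

\subsection{A generalization of Theorem \ref{thm:main} to vector bundles}\label{sec:bundle}

For a smooth variety $V$ and $M\in\bfE(V)$, we define the Hodge class
\[
c(M):=(1-q^{-1})^{-1}\,\mC(\nu_0M)|_{t=0,\ y=q^{-1}}\ \in K(V)\otimes\RR .
\]
It commutes with projective direct images, and on a point it equals $\spec(M)$.

Let $\varpi\colon X\to B$ be a vector bundle of rank $n$ on a smooth variety, with dual $Y$. We identify $K(X)$ and $K(Y)$ with $K(B)$, and set $\Lambda_x(X):=\sum_i(-x)^i[\wedge^iX]$. In the definitions of Section \ref{sec:zeta} and in \eqref{eq:L} we make three replacements:
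\begin{itemize}
\item the origin becomes the zero section;
\item $\chi(\PP^{n-1},\cdot)$ becomes the direct image from $\PP(X)$ to $B$;
\item $(1-x)^n$ becomes $\Lambda_x(Y)$.
\end{itemize}
The last class is invertible for $x\ne1$, since it differs from $(1-x)^n$ by a nilpotent element.

\begin{theorem}
For any $M\in\bfE(X)$, the fiberwise Fourier transform satisfies
\[
c(M^\wedge)=(-1)^n\Lambda_q(X)\Bigl\{c(\varpi_*\nu_0M)+L_{0+}(q^{-1})+\sum_{0<s<1}d_s(M)\Bigr\}.
\]
\end{theorem}

\begin{proof}
The proofs of Propositions \ref{prop:chamber} and \ref{prop:commute} are unchanged. Lemma \ref{lem:expand} holds with constant term $c(S|_B)$. Its first case is now the self-intersection formula, and its second case is local on $\PP(X)$.

Equality \eqref{eq:flat} holds because a class in $K(\CC_u\times B)$ has the same restriction to $u=0$ and to $u=1$. It yields \eqref{eq:jump}, and also $\kappa_{\nu_{0\pm}M}(1)=c(M)$. So, by Lemma \ref{lem:zero}, the expression in braces is $Z_{1-}(q^{-1})$.

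In \eqref{eq:kappa} the right side acquires the factor $[\det X]$, the class of the line spanned by $dw_1\wedge\dots\wedge dw_n$. Hence
\[
c(M^\wedge)=q^n[\det X]\,\Lambda_{1/q}(Y)\,Z_{1-}(q^{-1})=(-1)^n\Lambda_q(X)\,Z_{1-}(q^{-1}).\qedhere
\]
\end{proof}

\section{Fourier transforms of Airy connections in several variables}\label{sec:example}

Let $n,r\ge2$. Let $A:=(\CC_{\CC}[1]\,e^{v^r})^\wedge$ be the generalized Airy module, of rank $r-1$. Take a form $f$ of degree $d$ on $X=\CC^n$ that defines a smooth hypersurface $V\subset\PP^{n-1}$, and set
\[
M:=f^*A[n-1],\qquad s_0:=\frac{r-1}{rd}.
\]
Thus $M$ is the direct image of $\CC_{X\times\CC}[n+1]$ by the finite map $(z,v)\mapsto(z,v^r-vf(z))$.

For $0\le s<s_0$, the rescaling in \eqref{eq:nu} deforms this map, through finite maps, into $(z,v)\mapsto(z,v^r)$. So $\nu_sM$ is constant along $X$, with polynomial $h$ equal to $g(1/r)$. Its zeta function is $g(1/r)\bigl((1-qx)/(x-1)\bigr)^n$. In particular $d_{\mathrm{fin}}(M)=0$.

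For $s>s_0$ we have $1-ds<1/r$, and $\nu_{1-ds}$ deforms the curve $t=v^r$ into $t=0$. By Proposition \ref{prop:commute}, $\nu_{ds}A\simeq\CC_{\{0\}}(-1)$ in $\bfE(\CC)$. Away from the origin $f$ is smooth, so there $\nu_sM\simeq\CC_{\{f=0\}}(-1)[n-1]$. Hence $L_{s\pm}=qL_V$, where
\[
L_V(x):=(-1)^{n-1}(1-q)\sum_{\beta\ge1}\sum_p(-q)^p\chi\bigl(V,\Omega_V^p(\beta)\bigr)x^\beta .
\]

The only jump in $(0,1)$ is therefore at $s_0$, and Theorem \ref{thm:main} gives
\[
h(M^\wedge)=g(1/r)\,g(s_0)^n+q\bigl\{L_V(q^{-1})-L_V(q^{-s_0})\bigr\}.
\]
For $n=2$ this becomes $g(1/r)g(s_0)^2-dq\,g(s_0)$.

For instance, $r=3$ and $f=z_1z_2$ give $q+q^{4/3}+q^{5/3}+q^2$. This case can be checked directly. Integrating out $z_1$ and $z_2$ leaves a Tate twist of the cohomology of $e^{v^3+c/v}$ on $\CC^*$, with $c\neq0$, and the spectrum of this function is $1+q^{1/3}+q^{2/3}+q$.

\end{document}
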